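\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}

\begin{document}

\title{From square ice to Tracy-Widom}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the boundary of the frozen region of a uniformly random alternating sign matrix has GUE Tracy-Widom fluctuations, and that the outermost paths converge to the Airy line ensemble. The result holds for the six-vertex model with domain wall boundary conditions whenever $c\ge\max(a,b)$, in both the disordered and the antiferroelectric phase, and at every point of the arctic curve except the four points of tangency. The proof extracts from the Izergin-Korepin formula an exponential moment of the distance between the outermost path and an independent random walk. Together with the Gibbs property this gives the Airy line ensemble up to an independent random shift, and the same exponential moment shows that the shift is zero.
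\end{abstract}

\maketitle

\section{Introduction and results}\label{sect1}

\subsection{Introduction}

The Gumbel distribution describes the largest of many independent random variables, and its domain of attraction is classical. In \cite{JoGT} Johansson looked at the Tracy-Widom distribution in the same way, as an extreme value law for strongly dependent variables. Its domain of attraction is far less understood. The two ensembles in \cite{JoGT} are systems of non-intersecting paths, and they show two ways in which the outermost path can leave this domain. For paths on a cylinder the local structure at the edge changes, and the limit moves towards Gumbel. For paths with random starting points the local structure is unchanged, but the bulk displaces the whole edge, and the limit is a Tracy-Widom variable plus an independent shift.

Aggarwal and Huang \cite{AH} have since shown that a random shift is the only obstruction for paths that are locally Brownian and follow a parabola. To find the parabola and exclude the shift one must locate the edge with an error smaller than its fluctuations. This is usually done with a determinantal process or a Fredholm determinant. In this paper we do it for a classical example in which neither is available: the paths of a random alternating sign matrix, also known as square ice, and more generally of the six-vertex model with domain wall boundary conditions.

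At its free fermion point this model is equivalent to domino tilings of the Aztec diamond \cite{EKLP}. There the frozen region is bounded by the arctic circle \cite{JPS}, and the boundary converges to the Airy process \cite{JoArc}. For other weights the arctic curve was predicted in \cite{CP1}, \cite{CPZ}, and for uniform alternating sign matrices it was established by Aggarwal \cite{Ag}. The fluctuations at the points where the curve touches the sides of the square were found in \cite{Go}, \cite{GL}. At all other points the Tracy-Widom distribution has been expected. This is supported by simulations \cite{LKV}, \cite{PS}, and Colomo and Pronko \cite{CP3} derived it on the diagonal from a conjectured determinant formula. The closest rigorous result that we know of is due to Ayyer, Chhita and Johansson \cite{ACJ}. For uniform alternating sign matrices they proved that the maximum of the outermost path in the diagonal direction has GOE fluctuations, and they conjectured that the path converges to the Airy process. We prove this conjecture, for all the outer paths jointly and for all weights with $c\ge\max(a,b)$. (The stochastic six-vertex model, for which Tracy-Widom limits are known \cite{BCG}, lies in the ferroelectric phase $c<|a-b|$.)

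\subsection{The model}

An {\it alternating sign matrix} is an $n\times n$ matrix with entries $0,\pm1$, such that the non-zero entries in each row and column alternate in sign and sum to $1$. We number rows from the top and columns from the left. The sum of the first $i$ rows has ones in $i$ positions
$$
X_1(i)<X_2(i)<\dots<X_i(i)
$$
and zeros elsewhere. Thus $X_1(i)>j$ if and only if the top left $i\times j$ block of the matrix vanishes.

On the $n\times n$ grid draw $n$ paths with steps to the left and down. Path $m$ enters from the right in row $m$ and leaves row $i$ in column $X_m(i)$. This is a bijection onto the families of non-crossing, edge-disjoint paths that enter at the right end of every row and exit at the bottom of every column. Two paths may touch at a vertex. Give a vertex the weight $a$ if it is visited by no path or by two, $b$ if it is visited by one path that goes straight, and $c$ if it is visited by one path that turns. The {\it six-vertex model with domain wall boundary conditions} is the probability measure proportional to the product of these weights. For $a=b=c$ it is the uniform measure. We assume throughout that
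\begin{equation}\label{hyp}
a,b>0,\qquad c\ge\max(a,b).
\end{equation}

Put
\begin{equation}\label{gf}
g(d)=\begin{cases}0,&d<0,\\ b/a,&d=0,\\ (c/a)^2(b/a)^{d-1},&d>0,\end{cases}
\qquad
f(d)=\begin{cases}0,&d<0,\\ (a/c)^2,&d=0,\\ 1,&d>0,\end{cases}
\end{equation}
and for two integer sequences $S,X$ let
$$
V_i(S,X)=1_{\{S(i)<X(i)\}}\,f(X(i)-S(i-1))\in[0,1].
$$
The weight of a configuration is then
\begin{equation}\label{weight}
a^{n^2}\prod_{m=1}^n\Bigl(\frac ca\Bigl(\frac ba\Bigr)^{n-X_m(m)}
\prod_{i=m+1}^n g(X_m(i-1)-X_m(i))\,V_i(X_m,X_{m+1})\Bigr).
\end{equation}

\subsection{The arctic curve}

Let $[x]$ denote $\sin x$ if $c<a+b$, $x$ if $c=a+b$, and $\sinh x$ if $c>a+b$. We call these cases I, II and III. After multiplying the weights by a constant we can write
\begin{equation}\label{param}
a=[s],\qquad b=[\omega-s],\qquad c=[\omega],\qquad 0<s<\omega.
\end{equation}
In case I the numbers $s,\omega-s,\pi-\omega$ are the angles of a triangle with sides $a,b,c$, and (\ref{hyp}) says that $\pi-\omega\ge\max(s,\omega-s)$. Define
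\begin{equation}\label{zQ}
\varphi(\xi)=\frac{[\omega]}{[\xi][\omega-\xi]},\qquad
z(\xi)=\frac{[s-\xi]}{[\omega-s+\xi]},\qquad
Q(\xi)=\frac{[\omega-\xi]}{[\xi]}.
\end{equation}
We check at the beginning of section \ref{sect2} that for $0<\xi<s$
\begin{equation}\label{nu}
\nu_\xi(d)=g(d)z(\xi)^d/Q(\xi),\qquad d=0,1,2,\dots,
\end{equation}
is a probability distribution. It is the step distribution of an isolated path.

Let $\kappa=\pi/\omega$ and $u_0(\xi)=\sin\kappa\xi/\sin\kappa(s-\xi)$. Set $u=u_0$ in cases I and II, and
\begin{equation}\label{udef}
u(\xi)=u_0(\xi)\prod_{j=1}^\infty u_0(\xi+\ii\pi j)\,u_0(\xi-\ii\pi j)
\end{equation}
in case III, where it is a quotient of two theta functions. For $0<\xi<s$ and real $\tau,\rho$ put
\begin{equation}\label{FG}
F(\xi)=\log\frac{[s-\xi]\,u(\xi)}{[\xi]},\qquad
G(\xi)=F(\xi)-\tau\log Q(\xi)-\rho\log z(\xi).
\end{equation}

\begin{proposition}\label{prop:curve}
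Let $\xi_0\in(0,s)$, and let $v$ and $\sigma^2$ be the mean and variance of $\nu_{\xi_0}$. There is a unique pair $(\tau,\rho)$ such that $G'(\xi_0)=G''(\xi_0)=0$. It lies in $(0,1)^2$, and $G'''(\xi_0)>0$. Define
\begin{equation}\label{alphabeta}
\beta=\frac{(G'''(\xi_0)/2)^{1/3}}{\varphi(s-\xi_0)},\qquad \alpha=\frac{2\beta^2}{\sigma^2}.
\end{equation}
As $\xi_0$ runs through $(0,s)$, the point $(\tau,\rho)$ traces a convex arc from the side $\tau=0$ to the side $\rho=0$, with $d\rho/d\tau=-v$ and $d^2\rho/d\tau^2=\sigma^4/(2\beta^3)$.
\end{proposition}

The proof is in section \ref{sect3}. The arc is the top left quarter of the arctic curve of \cite{CP1}, \cite{CPZ}. A reflection of the matrix in a horizontal or vertical line interchanges $a$ and $b$ and preserves (\ref{hyp}), so it is enough to study this quarter.

\subsection{Fluctuations of the frozen boundary}

Let $F_{TW}$ and $F_{GOE}$ be the Tracy-Widom distribution functions for GUE and GOE. The {\it Airy line ensemble} $\cA_1>\cA_2>\dots$ is the stationary family of continuous curves on $\mathbb{R}$ whose finite-dimensional distributions are determinantal with the extended Airy kernel \cite{CH1}. Its top curve is the Airy process, and $\cA_1(0)$ has distribution $F_{TW}$.

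Fix $\xi_0\in(0,s)$, take the constants from proposition \ref{prop:curve}, and let $i_n=\lfloor\tau n\rfloor$. We rescale the paths by
\begin{equation}\label{Ldef}
L^n_m(t)=-\frac{X_m(i)-\rho n+v(i-i_n)}{\beta n^{1/3}},\qquad t=\frac{i-i_n}{\alpha n^{2/3}},
\end{equation}
with linear interpolation between these {\it lattice times}. The following is our main result.

\begin{theorem}\label{thm:main}
Assume (\ref{hyp}). For every $\xi_0\in(0,s)$,
$$
\bigl(L^n_m(t)\bigr)_{m\ge1,\,t\in\mathbb{R}}\longrightarrow\bigl(\cA_m(t)-t^2\bigr)_{m\ge1,\,t\in\mathbb{R}}
$$
in distribution as $n\to\infty$, in the topology of uniform convergence on compact sets. In particular,
$$
\lim_{n\to\infty}\PP\Bigl[\frac{\rho n-X_1(\lfloor\tau n\rfloor)}{\beta n^{1/3}}\le x\Bigr]=F_{TW}(x).
$$
\end{theorem}

For the uniform measure the constants are elementary.

\begin{corollary}\label{cor:asm}
For a uniformly random alternating sign matrix the conclusion of theorem \ref{thm:main} holds for every $\tau\in(0,1/2)$, with
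$$
\rho=\frac{1+\tau-\sqrt{3\tau(2-\tau)}}2,\quad v=-\rho'(\tau),\quad \sigma^2=v(1+v),\quad
\beta=\Bigl(\frac{\sigma^4}{2\rho''(\tau)}\Bigr)^{1/3}.
$$
If $\mathcal{N}_n$ is the side of the largest square of zeros in the top left corner, then
$$
\lim_{n\to\infty}\PP\Bigl[\frac{(1-\sqrt3/2)\,n-\mathcal{N}_n}{2^{-4/3}\,3^{-1/6}\,n^{1/3}}\le x\Bigr]=F_{TW}(x).
$$
\end{corollary}

We also obtain the theorem of \cite{ACJ}, which is the case $a=b=c$, $v=1$ of the next statement.

\begin{corollary}\label{cor:goe}
Under the assumptions of theorem \ref{thm:main},
$$
\lim_{n\to\infty}\PP\Bigl[\frac{(\rho+v\tau)n-\min_{1\le i\le n}(X_1(i)+vi)}{2^{-2/3}\beta n^{1/3}}\le x\Bigr]=F_{GOE}(x).
$$
\end{corollary}

These three results are proved in section \ref{sect6}.

\subsection{An exponential moment}

We have no formula for the distribution of $X_1(i)$. What we can compute is how far an independent random walk can be pushed towards the first path before it meets it. Let $d_1,d_2,\dots$ be independent with law $\nu_\eta$, independent also of the paths, and set
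\begin{equation}\label{Ydef}
Y=\min_{1\le i\le n}\bigl(X_1(i)+d_1+\dots+d_{i-1}\bigr).
\end{equation}

\begin{theorem}\label{thm:exp}
Uniformly for $n\ge1$ and for $\xi,\eta$ in a compact subset of $(0,s)$,
\begin{equation}\label{expid}
\EE\Bigl[\Bigl(\frac{z(\xi)}{z(\eta)}\Bigr)^{Y}\Bigr]=\bigl(1+O(|\xi-\eta|)\bigr)\,e^{n(F(\xi)-F(\eta))}.
\end{equation}
\end{theorem}

The theorem is proved in section \ref{sect2}. The idea of probing the arctic curve with one additional path is the tangent method of Colomo and Sportiello \cite{CS}, made rigorous on the macroscopic scale in \cite{Ag}. Here we tilt both ends of the additional path, and we take $\xi-\eta$ of order $n^{-1/3}$, so that it meets the curve only in a window of length $n^{2/3}$. In this range (\ref{expid}) is an analogue of an identity of Rains \cite{Ra} for last-passage percolation with boundary weights. In section \ref{sect4} we use it to localize a maximum, much as Rains' identity is used in \cite{EJS}. In section \ref{sect5} we pass from the first path to all paths by the resampling method of Corwin and Hammond \cite{CH1}, \cite{CH2}.

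A family $\cL_1>\cL_2>\dots$ of random continuous functions on $\mathbb{R}$ has the {\it Brownian Gibbs property} if the following holds for all $k$ and $t_1<t_2$. Given all other values, the law of $\cL_1,\dots,\cL_k$ on $(t_1,t_2)$ is that of independent Brownian bridges conditioned to avoid each other and $\cL_{k+1}$. All our Brownian bridges have variance $2$ per unit time. In this normalization the main theorem of \cite{AH} reads as follows.

\begin{theorem}[Aggarwal and Huang]\label{thm:AH}
Let $\cL$ have the Brownian Gibbs property. Suppose that for every $\epsilon>0$ there is an $M$ such that $\PP[|\cL_1(t)+t^2|\le\epsilon t^2+M]\ge1-\epsilon$ for all $t$. Then $\cL$ has the law of $(\cA_m(t)-t^2+\Theta_1t+\Theta_0)_{m,t}$, where the random pair $(\Theta_0,\Theta_1)$ is independent of $\cA$.
\end{theorem}

It remains to rule out the shift $\Theta_0$, which is of the kind that occurs for deformed GUE in \cite{JoGT}. We show that (\ref{expid}) determines its exponential moments, and that they do not depend on $a,b,c$ or $\xi_0$. They can therefore be read off from one point on the boundary of the Aztec diamond.

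\begin{remark}
Theorem \ref{thm:main} should hold whenever $c>|a-b|$. We do not prove it for $c<\max(a,b)$. The main obstacle is that the monotonicity in lemma \ref{lem:mono} is then lost.
\end{remark}

\section{The exponential moment}\label{sect2}

In all three cases the addition formulas give $b[\xi]+c[s-\xi]=a[\omega-\xi]$ and
\begin{equation}\label{zdiff}
z(\xi)-z(\eta)=\frac{c\,[\eta-\xi]}{[\omega-s+\xi][\omega-s+\eta]},\qquad
a-bz(\eta)=\frac{c\,[\eta]}{[\omega-s+\eta]}.
\end{equation}
Hence, for $0<\xi<s$, we have $0<z(\xi)<a/b$ and
$$
\sum_{d\ge0}g(d)z(\xi)^d=\frac ba+\frac{c^2z(\xi)}{a(a-bz(\xi))}=Q(\xi),
$$
so $\nu_\xi$ is a probability distribution. We also have
\begin{equation}\label{logder}
(\log z)'(\xi)=-\varphi(s-\xi),\qquad(\log Q)'(\xi)=-\varphi(\xi).
\end{equation}

We will need three Laplace transforms. Let $\lambda$ be Lebesgue measure in cases I and II, and $\lambda=2\sum_{x\in2\mathbb{Z}}\delta_x$ in case III. For $0<\gamma\le\omega$ put
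$$
\mu_\gamma(x)=\frac{e^{\pi x}-e^{\gamma x}}{e^{\pi x}-1}\quad\text{in case I},\qquad
\mu_\gamma(x)=\min(1,e^{\gamma x})\quad\text{in cases II and III}.
$$
For $n\ge0$ let $K_n(\zeta)=\kappa/\sin\kappa\zeta$ in cases I and II, and
$$
K_n(\zeta)=\sum_{j\in\mathbb{Z}}\frac{\kappa\,e^{2\ii jn\kappa s}}{\sin\kappa(\zeta+\ii\pi j)}
$$
in case III. Then
\begin{align}
\frac{[\gamma]}{[\zeta][\gamma-\zeta]}&=\int e^{-\zeta x}\mu_\gamma(x)\,d\lambda(x),&&0<\re\zeta<\gamma,\label{L1}\\
K_0(\zeta)&=\int \frac{e^{-\zeta x}}{1+e^{-\omega x}}\,d\lambda(x),&&0<\re\zeta<\omega,\label{L2}\\
\frac{u'(\zeta)}{u(\zeta)}&=\int e^{-\zeta x}\,\frac{e^{\omega x}-e^{sx}}{e^{\omega x}-1}\,d\lambda(x),&&0<\re\zeta<s.\label{L3}
\end{align}
In cases I and II these are standard integrals. Case III follows from case II by summing over the translates $\zeta+\ii\pi j$ and using the Poisson summation formula. Formula (\ref{L1}) is the usual starting point for asymptotics of the partition function \cite{ZJ}, \cite{BL}.

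Write $w(x)=e^{-sx}\mu_\omega(x)$, $\langle f_1,f_2\rangle=\int f_1f_2\,w\,d\lambda$ and $e_\xi(x)=e^{\xi x}$. By (\ref{L1}), $\langle e_\xi,e_{\xi'}\rangle=\varphi(s-\xi-\xi')$ when $s-\omega<\xi+\xi'<s$. Let $p_0,p_1,\dots$ be the orthonormal polynomials for $w\,d\lambda$. For $\xi,\xi'\in(0,s)$ with $\xi+\xi'\neq s$ define
\begin{equation}\label{Ddef}
D_n(\xi,\xi')=\varphi(s-\xi-\xi')-\sum_{j=0}^{n-1}\langle e_\xi,p_j\rangle\langle e_{\xi'},p_j\rangle.
\end{equation}

\begin{lemma}\label{lem:exact}
Let $\xi,\eta\in(0,s)$ be distinct and $r=z(\xi)/z(\eta)$. The number
\begin{equation}\label{exact}
\frac{D_n(\xi,s-\eta)}{\varphi(\eta-\xi)}\Bigl(\frac{[s-\xi][\eta]}{[\xi][s-\eta]}\Bigr)^n
\end{equation}
lies between $\EE[r^{Y-1}]$ and $\EE[r^Y]$.
\end{lemma}

\begin{proof}
Give the vertex $(i,j)$ the weights (\ref{param}) with $s$ replaced by $s_{ij}=s-\xi_i-\xi_j'$. The Izergin-Korepin formula \cite{ICK}, see also \cite{BL}, states that the total weight of all configurations is
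\begin{equation}\label{IK}
\frac{\prod_{i,j}[s_{ij}][\omega-s_{ij}]}{\prod_{i<j}[\xi_j-\xi_i][\xi'_j-\xi'_i]}\,\det\bigl(\varphi(s_{ij})\bigr).
\end{equation}
This is an identity of analytic functions, so the weights need not be positive. Add a row $0$ with parameter $\xi$ and a column $0$ with parameter $s-\eta$ to our grid, and let all other parameters tend to $0$. Call the total weight $Z^+$, and let $Z$ be the total weight for the original grid. The quotient of the two determinants is a Schur complement. In the limit it is taken with respect to the Gram matrix of $1,x,\dots,x^{n-1}$, so it equals $D_n(\xi,s-\eta)$. Hence (\ref{exact}) equals
\begin{equation}\label{ratio}
\frac{Z^+}{Z\,c\,[\omega-s+\xi]^n[\omega-\eta]^n}.
\end{equation}

We now compute (\ref{ratio}) directly. A configuration on the larger grid consists of a configuration on the original grid and one new path, which enters in row $0$ and exits in column $0$. Suppose that the new path leaves row $0$ in column $k$. The case $k=0$ contributes $1$ to (\ref{ratio}). If $1\le k\le n$, the path reaches column $0$ in some row $l$, $1\le l\le n$, and it leaves row $i<l$ in a column $S(i)\ge1$, where $S(0)=k$. Put $S(l)=0$. Row $0$ and column $0$ contribute to (\ref{ratio}) the factor
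\begin{equation}\label{fac1}
\frac{c\,[\eta-\xi]}{[\omega-s+\xi][\omega-\eta]}\,z(\xi)^{k-1}Q(\eta)^{1-l}.
\end{equation}
The new path multiplies the weight of the original grid by $\Gamma\prod_{i\le l}V_i(S,X_1)$, where
$$
\Gamma=\frac ca\Bigl(\frac ba\Bigr)^{S(l-1)-1}\prod_{i=1}^{l-1}g(S(i-1)-S(i)).
$$

Consider the walk $S_k(i)=k-d_1-\dots-d_i$. Summing a geometric series and using (\ref{zdiff}), we find that the probability that $S_k(i)=S(i)$ for $i<l$ and $S_k(l)\le0$ is
\begin{equation}\label{fac2}
\Gamma z(\eta)^kQ(\eta)^{-l}\frac{c}{a-bz(\eta)}=\Gamma z(\eta)^kQ(\eta)^{1-l}\,\frac{[\omega-s+\eta]}{[\omega-\eta]}.
\end{equation}
By (\ref{zdiff}) again, $\Gamma$ times (\ref{fac1}) equals $r^k-r^{k-1}$ times (\ref{fac2}). On the event just considered $V_i(S_k,X_1)$ equals $V_i(S,X_1)$ for $i\le l$, and equals $1$ for $i>l$. If instead $S_k(n)\ge1$, then $V_n(S_k,X_1)=0$, since $X_1(n)=1$. Therefore (\ref{ratio}) equals
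$$
\EE\Bigl[1+\sum_{k=1}^n(r^k-r^{k-1})\prod_{i=1}^nV_i(S_k,X_1)\Bigr].
$$
The product is $1$ for $k<Y$, is $0$ for $k>Y$, and belongs to $[0,1]$ for $k=Y$. Since $1\le Y\le n$, the lemma follows.
\end{proof}

To estimate $D_n$ we compare $w$ with a weight for which the projection of $e_\xi$ onto the polynomials is an explicit contour integral. In cases I and II it is a Meixner-Pollaczek weight.

\begin{lemma}\label{lem:D}
Uniformly for $n\ge1$ and for $\xi,\xi'$ in a compact subset $J$ of $(0,s)$ with $\xi+\xi'\ne s$,
$$
D_n(\xi,\xi')=\bigl(u(\xi)u(\xi')\bigr)^n\Bigl(\frac1{s-\xi-\xi'}+O(1)\Bigr).
$$
\end{lemma}

\begin{proof}
Let $w_0(x)=e^{-sx}/(1+e^{-\omega x})$, and let $\langle\cdot,\cdot\rangle_0$ be the bilinear form of $w_0\,d\lambda$. The function $w/w_0-1$ equals $\sinh((\pi/2-\omega)x)/\sinh(\pi x/2)$ in case I, and $e^{-\omega|x|}$ in the other cases. So $w/w_0$ is bounded above and below, and by (\ref{hyp})
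$$
|w/w_0-1|\le e^{-\max(s,\omega-s)|x|}.
$$
Consequently
\begin{equation}\label{wdiff}
|w(x)-w_0(x)|\le\begin{cases}e^{-2sx},&x\ge0,\\ e^{-2(\omega-s)|x|},&x\le0.\end{cases}
\end{equation}

We collect some properties of $u$ and $K_n$. The function $u$ is positive on $(0,s)$ and has a simple zero at $0$, and
$$
u(\zeta+\omega)=u(\zeta),\qquad u(s-\zeta)=1/u(\zeta),\qquad K_n(\zeta+\omega)=-K_n(\zeta).
$$
From $|\sin(x+\ii y)|^2=\sin^2x+\sinh^2y$ we get
\begin{equation}\label{ubig}
|u(\zeta)|\ge1\quad\text{if}\quad s/2\le\re\zeta\le(s+\omega)/2.
\end{equation}
As $\im\zeta\to\pm\infty$, $u_0(\zeta)\to-e^{\mp\ii\kappa s}$ exponentially fast. Thus the product (\ref{udef}) converges, and in case III we have $u(\zeta+\ii\pi)=e^{-2\ii\kappa s}u(\zeta)$. In that case also $K_n(\zeta+\ii\pi)=e^{-2\ii n\kappa s}K_n(\zeta)$, so $u(\zeta)^{-n}K_n(\zeta-\xi)$ has period $\ii\pi$.

Fix $\zeta_+$ with $\max(s/2,\max J)<\zeta_+<s$, and let $\zeta_-=(s-\omega)/2$. Let $\mathcal{C}$ consist of the line $\re\zeta=\zeta_+$ oriented upwards and the line $\re\zeta=\zeta_-$ oriented downwards. In case III we work modulo $\ii\pi$, so that the lines are circles. In the other cases all integrands below decay exponentially as $|\im\zeta|\to\infty$. For $x$ in the support of $\lambda$ define
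\begin{equation}\label{Rdef}
R_\xi(x)=\frac1{2\pi\ii}\int_{\mathcal{C}}e^{\zeta x}\Bigl(\frac{u(\xi)}{u(\zeta)}\Bigr)^nK_n(\zeta-\xi)\,d\zeta.
\end{equation}
Between the lines there is a simple pole at $\xi$ and a pole of order $n$ at $0$, and no others. Hence $R_\xi-e_\xi$ is a polynomial of degree less than $n$, with coefficients analytic in $\xi$. By (\ref{ubig}) and periodicity, $|u|\ge1$ on $\mathcal{C}$, so
$$
|R_\xi(x)|\le Cu(\xi)^n\bigl(e^{\zeta_+x}+e^{\zeta_-x}\bigr)
$$
with $C$ independent of $n$ and of $\xi\in J$. Together with (\ref{wdiff}) this gives
\begin{equation}\label{Rbound}
\int|R_\xi|^2\,|w-w_0|\,d\lambda\le Cu(\xi)^{2n}.
\end{equation}

For $\xi'$ close to $0$, (\ref{L2}) shows that $\langle R_\xi,e_{\xi'}\rangle_0$ is the integral (\ref{Rdef}) with $e^{\zeta x}$ replaced by $K_0(s-\xi'-\zeta)$. The new integrand has period $\omega$, so we may replace $\zeta_-$ by $\zeta_-+\omega$. The only pole in the strip $\zeta_+<\re\zeta<\zeta_-+\omega$ is at $s-\xi'$, and the strip is encircled in the negative direction. Therefore
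\begin{equation}\label{R0}
\langle R_\xi,e_{\xi'}\rangle_0=\bigl(u(\xi)u(\xi')\bigr)^nK_n(s-\xi-\xi').
\end{equation}
By analytic continuation this holds for $0\le\xi'<s-\xi$. The right side vanishes to order $n$ at $\xi'=0$. Thus $\langle R_\xi,p\rangle_0=0$ for every polynomial $p$ of degree less than $n$.

Suppose that $\xi,\xi'\in(0,s)$ and $\xi+\xi'<s$. The first term in (\ref{Ddef}) is then $\langle e_\xi,e_{\xi'}\rangle$, and (\ref{Ddef}) does not change if we add polynomials of degree less than $n$ to $e_\xi$ and $e_{\xi'}$. We replace them by $R_\xi$ and $R_{\xi'}$. With $\psi=1-w_0/w$, the orthogonality just proved gives $\langle R_\xi,p_j\rangle=\langle\psi R_\xi,p_j\rangle$ for $j<n$, and $\langle R_\xi,R_{\xi'}\rangle_0=\langle R_\xi,e_{\xi'}\rangle_0$. Hence
\begin{align*}
D_n(\xi,\xi')&-\bigl(u(\xi)u(\xi')\bigr)^nK_n(s-\xi-\xi')\\
&=\int R_\xi R_{\xi'}(w-w_0)\,d\lambda-\sum_{j=0}^{n-1}\langle\psi R_\xi,p_j\rangle\langle\psi R_{\xi'},p_j\rangle.
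\end{align*}
By (\ref{wdiff}), both sides are meromorphic in $\xi'$ in a neighbourhood of $(0,s)$. So the identity also holds when $\xi+\xi'>s$. Since $\psi^2w\le C|w-w_0|$, it follows from (\ref{Rbound}) and the inequalities of Cauchy-Schwarz and Bessel that the right side is $O((u(\xi)u(\xi'))^n)$. Finally, $K_n(x)-1/x$ is bounded on $[-s,s]$, uniformly in $n$.
\end{proof}

\begin{proof} (Theorem \ref{thm:exp}).
We may assume that $\xi\ne\eta$. Use lemma \ref{lem:D} with $\xi'=s-\eta$. We have $u(s-\eta)=1/u(\eta)$ and $1/\varphi(x)=x+O(x^2)$, so (\ref{exact}) has the form of the right side of (\ref{expid}). By lemma \ref{lem:exact}, $\EE[r^Y]$ is (\ref{exact}) times a number between $1$ and $r=1+O(|\xi-\eta|)$.
\end{proof}

\section{The arctic curve}\label{sect3}

\begin{proof} (Proposition \ref{prop:curve}).
As a function of $\log z$, the function $\log Q$ has first derivative $v$ and second derivative $\sigma^2>0$. Regard $v$ and $\sigma^2$ as functions of $\xi$. By (\ref{logder}),
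\begin{equation}\label{Gprime}
\begin{gathered}
G'(\xi)=F'(\xi)+\tau\varphi(\xi)+\rho\,\varphi(s-\xi),\\
v=\frac{\varphi(\xi)}{\varphi(s-\xi)},\qquad v'=-\sigma^2\varphi(s-\xi).
\end{gathered}
\end{equation}
Since $v'\ne0$, the linear equations $G'(\xi_0)=G''(\xi_0)=0$ have a unique solution $(\tau,\rho)$.

In all three cases
$$
\mu_s(x)-\frac{e^{\omega x}-e^{sx}}{e^{\omega x}-1}=\mu_\omega(x)\,\frac{e^{sx}-1}{e^{\omega x}-1}.
$$
By (\ref{L1}) with $\gamma=s$ and (\ref{L3}), the Laplace transform of this function is $-F'$. Using (\ref{L1}) with $\gamma=\omega$ and $\varphi(s-\xi)=\varphi(\omega-s+\xi)$, we obtain for $0<\xi<s$
\begin{gather*}
G'(\xi)=\int e^{-\xi x}\mu_\omega(x)\,\frac{E(x)}{e^{\omega x}-1}\,d\lambda(x),\\
E(x)=\tau e^{\omega x}-(1-\rho)e^{sx}+(1-\tau)-\rho\,e^{(s-\omega)x}.
\end{gather*}

We use Descartes' rule of signs in Laguerre's form. The Laplace transform of a non-zero signed measure has at most as many zeros, counted with multiplicity, as the measure has sign changes. (A sign change at $x_1$ is removed by applying $d/d\xi+x_1$, and by Rolle's theorem this removes at most one zero.) In particular $E$ has at most three real zeros, and one of them is $x=0$. So $E(x)/(e^{\omega x}-1)$ has at most two sign changes, and $G'$ has at most two zeros in $(0,s)$.

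Since $\xi_0$ is a double zero, it is the only one, and $G'''(\xi_0)\ne0$. Moreover, equality holds in both counts, so the four coefficients of $E$ alternate in sign. As $\tau$ and $1-\tau$ cannot both be negative, this means that $0<\tau<1$ and $0<\rho<1$. The function $F'$ is bounded on $(0,s)$, so $G'(\xi)\to+\infty$ as $\xi\to0+$. Hence $G'\ge0$ and $G'''(\xi_0)>0$.

Differentiating the two equations for $(\tau,\rho)$ with respect to $\xi_0$ and using (\ref{Gprime}) gives
$$
\rho'=-v\tau',\qquad G'''(\xi_0)=\tau'\sigma^2\varphi(s-\xi_0)^2.
$$
So $\tau'>0$ and $d^2\rho/d\tau^2=-v'/\tau'=\sigma^4/(2\beta^3)$. Finally, $\tau\varphi(\xi_0)+\rho\,\varphi(s-\xi_0)=-F'(\xi_0)$ is bounded, so $\tau\to0$ as $\xi_0\to0$, and $\rho\to0$ as $\xi_0\to s$.
\end{proof}

\section{The first path}\label{sect4}

From now on fixed times are rounded to lattice times, and heights to possible values of (\ref{Ldef}), without comment. We say that random variables $A_n(t_0)$, $t_0\in\mathbb{R}$, are {\it bounded above} if
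$$
\lim_{M\to\infty}\,\sup_{t_0\in\mathbb{R}}\,\limsup_{n\to\infty}\PP[A_n(t_0)>M]=0.
$$
The terms {\it bounded below} and {\it bounded} are used in the same sense.

Fix real numbers $t_0,p,q$, and let $i_0$ be the row that corresponds to $t_0$. For large $n$ define $\xi$ and $\eta$ by
\begin{equation}\label{xieta}
\log\frac{z(\xi)}{z(\xi_0)}=-\frac{p+t_0}{\beta n^{1/3}},\qquad
\log\frac{z(\eta)}{z(\xi_0)}=\frac{q-t_0}{\beta n^{1/3}}.
\end{equation}
Let $U$ be a two-sided random walk, independent of the paths, with $U(i_0)=0$. Its increments $U(i+1)-U(i)$ have law $\nu_\xi$ for $i<i_0$ and $\nu_\eta$ for $i\ge i_0$. With $t$ and $i$ related as in (\ref{Ldef}), put
$$
W^n_{p,q}(t)=-\frac{U(i)-v(i-i_0)}{\beta n^{1/3}}-2t_0(t-t_0).
$$
Since $\alpha\sigma^2/\beta^2=2$, Donsker's theorem gives
\begin{equation}\label{Wlim}
W^n_{p,q}(t_0+t)\longrightarrow\sqrt2\,B(t)-2p\max(-t,0)-2q\max(t,0)
\end{equation}
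in distribution, where $B$ is a standard two-sided Brownian motion. Let $\ell(t)=2t_0t-t_0^2$ be the tangent to $t^2$ at $t_0$, and define
\begin{equation}\label{chidef}
\chi^n_{p,q}=\max_t\bigl(L^n_1(t)+\ell(t)+W^n_{p,q}(t)\bigr).
\end{equation}
The maximum is over the times of all the rows $1\le i\le n$. Let $t^n_{p,q}$ be the first time at which it is attained.

\begin{lemma}\label{lem:limit}
For all real $t_0,p,q$,
\begin{equation}\label{rains}
\lim_{n\to\infty}\EE\bigl[e^{(p+q)\chi^n_{p,q}}\bigr]=e^{(p^3+q^3)/3}.
\end{equation}
\end{lemma}

\begin{proof}
Let $r=z(\xi)/z(\eta)$, so that $\beta n^{1/3}\log r=-(p+q)$. Take the sum $d_1+\dots+d_{i_0-1}$ out of the minimum (\ref{Ydef}). Since $r^d\nu_\eta(d)=\nu_\xi(d)Q(\xi)/Q(\eta)$,
$$
\EE[r^Y]=\Bigl(\frac{Q(\xi)}{Q(\eta)}\Bigr)^{i_0-1}\EE\bigl[r^{\min_i(X_1(i)+U(i))}\bigr].
$$
The last minimum equals $\rho n-v(i_0-i_n)-\beta n^{1/3}(\chi^n_{p,q}-t_0^2)$. By theorem \ref{thm:exp},
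\begin{align*}
\log\EE\bigl[e^{(p+q)\chi^n_{p,q}}\bigr]={}&n\bigl(G(\xi)-G(\eta)\bigr)-(i_0-i_n)\Bigl(\log\frac{Q(\xi)}{Q(\eta)}-v\log r\Bigr)\\
&+(p+q)t_0^2+o(1).
\end{align*}
Expand $G$ to third order and $\log Q$ to second order in $\log z$. By (\ref{alphabeta}), (\ref{logder}) and (\ref{xieta}), the limit is
$$
\frac{(p+t_0)^3+(q-t_0)^3}3-t_0\bigl((p+t_0)^2-(q-t_0)^2\bigr)+(p+q)t_0^2=\frac{p^3+q^3}3.\qedhere
$$
\end{proof}

The limit does not depend on $t_0$, and $p+q$ may have either sign. These two facts give the next lemma.

\begin{lemma}\label{lem:first}
Let $p,q$ be real.

\noindent{\rm(i)} For every $\theta>0$, $\sup_{t_0}\limsup_n\EE[e^{\theta\chi^n_{p,q}}]<\infty$. In particular $L^n_1(t_0)+t_0^2$ is bounded above.

\noindent{\rm(ii)} The variables $\chi^n_{p,q}$ and $t^n_{p,q}-t_0$ are bounded.

\noindent{\rm(iii)} For every $\epsilon>0$ there are $R$ and $M$ such that, for all $t_0$,
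$$
\liminf_{n\to\infty}\PP\Bigl[\max_{|t-t_0|\le R}\bigl(L^n_1(t)+t^2\bigr)\ge-M\Bigr]\ge1-\epsilon.
$$
\end{lemma}

\begin{proof}
The law of the maximum in (\ref{chidef}) over $t\ge t_0$ does not depend on $p$, and the law of the maximum over $t\le t_0$ does not depend on $q$. Hence
$$
\EE\bigl[e^{\theta\chi^n_{p,q}}\bigr]\le\EE\bigl[e^{\theta\chi^n_{\theta-q,q}}\bigr]+\EE\bigl[e^{\theta\chi^n_{p,\theta-p}}\bigr].
$$
Now (i) follows from (\ref{rains}) and $\chi^n_{p,q}\ge L^n_1(t_0)+t_0^2$.

We claim that $t^n_{p,q}-t_0$ is bounded if $\chi^n_{p,q}$ is bounded below. The laws $\nu_\xi$ increase stochastically with $z(\xi)$. Couple the steps of the walks for $(p,q)$ and $(p-1,q-1)$ through their quantile functions, and let $\Delta=W^n_{p-1,q-1}-W^n_{p,q}$. Then $\Delta(t)$ is non-decreasing as $t$ moves away from $t_0$ in either direction. For fixed $R$ the mean of $\Delta(t_0\pm R)$ tends to $2R$. Its variance tends to $0$, because the difference of two coupled steps tends to $0$ in $L^2$. So, outside an event whose probability tends to $0$,
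$$
|t^n_{p,q}-t_0|>R\quad\text{implies}\quad\chi^n_{p-1,q-1}\ge\chi^n_{p,q}+R.
$$
Since $\chi^n_{p-1,q-1}$ is bounded above by (i), the claim follows.

By (\ref{rains}) and Markov's inequality, $\chi^n_{-1,-1}$ is bounded below. The claim and (\ref{Wlim}) then show that for every $\epsilon>0$ there are $R$ and $M$ such that, for all $t_0$,
$$
\liminf_{n\to\infty}\PP\Bigl[\max_{|t-t_0|\le R}\bigl(L^n_1(t)+\ell(t)\bigr)\ge-M\Bigr]\ge1-\epsilon.
$$
This gives (iii), since $t^2\ge\ell(t)$. Together with (\ref{Wlim}) it also shows that $\chi^n_{p,q}$ is bounded below for all $p,q$, and (ii) follows from (i) and the claim.
\end{proof}

\section{The line ensemble}\label{sect5}

In this section we prove the following proposition.

\begin{proposition}\label{prop:tight}
The sequence $L^n$ is tight. Every subsequential limit $\cL$ has the Brownian Gibbs property, and the family $\cL_1(t)+t^2$, $t\in\mathbb{R}$, is tight.
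\end{proposition}

Let $t_1<t_2$ be lattice times, corresponding to rows $i_1<i_2$. By {\it boundary data} we mean initial heights $x=(x_1,\dots,x_k)$, final heights $y=(y_1,\dots,y_k)$, and a floor $h$. The floor is either $-\infty$ or an integer sequence $X_{k+1}$ rescaled as in (\ref{Ldef}). Take $k$ independent bridges $X_1,\dots,X_k$ of the walk whose decrements have law $\nu_{\xi_0}$, with rescaled endpoints $x$ and $y$. Reweight them by
\begin{equation}\label{reweight}
\prod_{m=1}^k\prod_{i=i_1+1}^{i_2}V_i(X_m,X_{m+1}),
\end{equation}
omitting $m=k$ if $h=-\infty$. When the total weight is positive, we denote the law of the rescaled paths by $P^n_{x,y,h}$.

The factors $z(\xi_0)^d/Q(\xi_0)$ do not affect a bridge. So by (\ref{weight}), the conditional law of $L^n_1,\dots,L^n_k$ on $[t_1,t_2]$, given everything except their values in $(t_1,t_2)$, is $P^n_{x,y,h}$ with $x_m=L^n_m(t_1)$, $y_m=L^n_m(t_2)$ and $h=L^n_{k+1}$. We will also use this when $t_1$ is the first, and $t_2$ the last, lattice time in a given interval at which $L^n_k$ lies above a given curve. That is allowed, since the event that these times take given values is determined by the data on which we condition.

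\begin{lemma}\label{lem:mono}
If $x\le x'$, $y\le y'$ and $h\le h'$, and both measures are defined, then $P^n_{x,y,h}$ is stochastically smaller than $P^n_{x',y',h'}$.
\end{lemma}

\begin{proof}
Regard the unnormalized weight as a function $\mathcal{W}$ of all the integers $X_m(i)$, including the boundary data. It is a product of factors, each of which is $g$, $f$ or $1_{\{d>0\}}$ evaluated at the difference of two variables. By (\ref{hyp}) these three sequences are log-concave, and their supports are intervals. Hence
$$
\mathcal{W}(X\vee X')\,\mathcal{W}(X\wedge X')\ge\mathcal{W}(X)\,\mathcal{W}(X').
$$
If $X$ and $X'$ have ordered boundary data, then $X\vee X'$ and $X\wedge X'$ have the larger and the smaller data respectively. The lemma now follows from Holley's inequality, which holds for weights with zeros by the four functions theorem \cite{AD}. There are finitely many configurations, so a floor $-\infty$ is the same as a very low finite floor.
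\end{proof}

\begin{lemma}\label{lem:inv}
Let $t_1,t_2,x,y,h$ depend on $n$ and converge, with $h$ equal to $-\infty$ or converging uniformly to a continuous function. Suppose that in the limit $t_1<t_2$, $x_1>\dots>x_k>h(t_1)$ and $y_1>\dots>y_k>h(t_2)$. Then $P^n_{x,y,h}$ is defined for large $n$, and converges to the law of Brownian bridges $B_m$ from $x_m$ to $y_m$ conditioned on $B_1>\dots>B_k>h$.
\end{lemma}

\begin{proof}
The independent bridges converge to independent Brownian bridges by the conditioned invariance principle \cite{Li}, and we may assume that they converge uniformly almost surely. The factor (\ref{reweight}) lies in $[0,1]$. It is eventually $1$ if the limiting curves and the floor are strictly ordered, and eventually $0$ if two of them cross. The first event has positive probability, and touching without crossing has probability zero \cite[section 2]{CH1}. Now use dominated convergence.
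\end{proof}

By compactness, the bounds that we deduce from lemma \ref{lem:inv} hold uniformly when $t_1$ and $t_2$ range over disjoint compact intervals.

\begin{proof} (Proposition \ref{prop:tight}).

{\it Step 1: $L^n_1(t_0)+t_0^2$ is bounded.}
The upper bound is in lemma \ref{lem:first}(i). Take $\epsilon,R,M$ as in lemma \ref{lem:first}(iii), and apply that statement at the two points $t_0\pm(R+1)$. With asymptotic probability at least $1-2\epsilon$ there are a first time $t_1\in[t_0-2R-1,t_0-1]$ and a last time $t_2\in[t_0+1,t_0+2R+1]$ at which $L^n_1(t)\ge-t^2-M$.

By lemma \ref{lem:mono}, $L^n_1$ on $[t_1,t_2]$ then dominates a free bridge from $-t_1^2-M$ to $-t_2^2-M$. At time $t_0$ this bridge is asymptotically Gaussian, with mean at least $-t_0^2-M-(2R+1)^2$ and variance at most $2R+1$. Since $R$ and $M$ do not depend on $t_0$, the lower bound follows.

{\it Step 2: $\max_{|t|\le T}|L^n_k(t)|$ is tight for all $k$ and $T\ge1$.}
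For the upper bound use $L^n_k\le L^n_1\le\chi^n_{0,0}-W^n_{0,0}$ with $t_0=0$. For the lower bound we may assume that $k\ge2$. Given $\epsilon$, choose $M$ by step 1 so that $\limsup_n\PP[|L^n_1(t)+t^2|>M]\le\epsilon$ for all $t$. Let $I=[t_0-R,t_0+R]$, and let $h$ be the affine function equal to $-t^2+M$ at the two ends of $I$. Then $h(t_0)=-t_0^2-R^2+M$.

Suppose that $L^n_1\le h$ at the ends of $I$ and that $L^n_k\le h$ on $I$. Then the first $k-1$ paths on $I$ are dominated by the ensemble with floor $h$ and endpoints $h+(k-m)\sqrt R$, $1\le m<k$. By lemma \ref{lem:inv} and Brownian scaling, the top path of this ensemble at time $t_0$ converges in distribution to $h(t_0)+\sqrt R\,\Xi$, where the law of $\Xi$ depends only on $k$. Therefore
$$
\limsup_{n\to\infty}\PP[L^n_k\le h\text{ on }I]\le3\epsilon+\PP\bigl[\sqrt R\,\Xi\ge R^2-2M\bigr]\le4\epsilon
$$
if $R$ is large enough.

Use this with $t_0=\pm(T+R)$. We obtain an $M'$ such that, with asymptotic probability at least $1-8\epsilon$, there are a first time $t_1\in[-T-2R,-T]$ and a last time $t_2\in[T,T+2R]$ at which $L^n_k\ge-M'$. On $[t_1,t_2]$ the first $k$ paths then dominate the ensemble without a floor in which path $m$ starts and ends at $-M'-m$. The minimum of that ensemble is tight by lemma \ref{lem:inv}.

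{\it Step 3: equicontinuity.}
Fix $k,T,M,\epsilon$ and let $\delta$ be small. Cover $[-T,T]$ by $O(1/\delta)$ subintervals of length $\delta$. Suppose that $|L^n_k|\le M$ on $[-T-1,T+1]$, and that $L^n_k(t')<L^n_k(t)-3\epsilon$ for two lattice times $t<t'\le t+\delta$ in $[-T,T]$. Then there are a subinterval $I$ and a level $l\in\epsilon\mathbb{Z}$, $|l|\le M+\epsilon$, with the following property. If $t_1$ is the first lattice time in $I$ at which $L^n_k\ge l$, then $L^n_k$ falls below $l-2\epsilon$ during $[t_1,t_1+2\delta]$.

Fix $I$ and $l$. If $t_1$ exists and $L^n_k(T+1)\ge-M$, the first $k$ paths on $[t_1,T+1]$ dominate the ensemble without a floor in which path $m$ goes from $l-m\epsilon/k$ to $-M-m$. The probability that Brownian bridges with these endpoints do not meet is bounded below, independently of $t_1$, $l$ and $\delta$. So by lemma \ref{lem:inv}, the fall has asymptotic probability at most $Ce^{-1/(C\delta)}$, where $C$ does not depend on $\delta$. The sum over the $O(1/\delta)$ pairs $(I,l)$ tends to $0$ with $\delta$.

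Rapid increases are excluded by the same argument with time reversed. Together with step 2 this proves that $L^n$ is tight. Let $\cL$ be a limit along a subsequence. By step 1 the family $\cL_1(t)+t^2$ is tight. We may assume that $L^n\to\cL$ almost surely along the subsequence.

{\it Step 4: $\cL_k(t)>\cL_{k+1}(t)$ almost surely, for fixed $k$ and $t$.}
Let $\Lambda_n$ be the conditional law of $L^n_k(t)$ given the boundary data of the first $k$ paths on $[t-1,t+1]$. Fix an outcome for which these data converge. For $\delta>0$ let $\Lambda_n^\delta$ be the corresponding law when both endpoints of path $m$ are raised by $(k+1-m)\delta$. By lemma \ref{lem:mono}, $\Lambda_n^\delta$ lies stochastically between $\Lambda_n$ and the translate of $\Lambda_n$ by $k\delta$. By lemma \ref{lem:inv}, $\Lambda_n^\delta$ converges to a law $\Lambda^\delta$. It follows that $\Lambda_n$ converges to a law $\Lambda=\lim_{\delta\to0}\Lambda^\delta$, and that $\Lambda^\delta$ lies between $\Lambda$ and its translate by $k\delta$.

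The support of $\Lambda^\delta$ is not bounded above, so $\Lambda$ is not a point mass. Each $\Lambda^\delta$ is a marginal of a Gaussian measure conditioned on a convex set, so it is log-concave. Hence $\Lambda$ is log-concave, and therefore has a density \cite{Bo}. By Fatou's lemma, for every $\epsilon>0$,
$$
\PP[\cL_k(t)=\cL_{k+1}(t)]\le\EE\bigl[\Lambda([\cL_{k+1}(t)-\epsilon,\cL_{k+1}(t)+\epsilon])\bigr],
$$
and the right side tends to $0$ with $\epsilon$.

{\it Step 5: the Gibbs property.}
Fix $k$ and $t_1<t_2$. By step 4, the boundary data of $L^n_1,\dots,L^n_k$ on $[t_1,t_2]$ almost surely satisfy the assumptions of lemma \ref{lem:inv}. Let $\Phi$ be a bounded continuous function of these $k$ paths on $[t_1,t_2]$, and let $\Phi'$ be a bounded continuous function of finitely many of the remaining values. Pass to the limit in
$$
\EE[\Phi'\,\Phi]=\EE\Bigl[\Phi'\int\Phi\,dP^n_{x,y,h}\Bigr].
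$$
We find that the conditional law of $\cL_1,\dots,\cL_k$ on $(t_1,t_2)$ is that of Brownian bridges conditioned to avoid each other and $\cL_{k+1}$. In particular, the curves of $\cL$ are almost surely strictly ordered at all times.
\end{proof}

\section{The random shift}\label{sect6}

\begin{proof} (Theorem \ref{thm:main}).
Let $\cL$ be a subsequential limit of $L^n$. By proposition \ref{prop:tight} and theorem \ref{thm:AH} we can write
$$
\cL_m(t)=\cA_m(t)-t^2+\Theta_1t+\Theta_0,
$$
with $(\Theta_0,\Theta_1)$ independent of $\cA$. The families $\cL_1(t)+t^2$ and $\cA_1(t)$, $t\in\mathbb{R}$, are both tight, so $\Theta_1=0$. We have to show that $\Theta_0=0$.

For $\theta>0$ let
$$
\chi_\theta=\sup_{t\in\mathbb{R}}\bigl(\cA_1(t)-t^2+\sqrt2\,B(t)-\theta|t|\bigr),
$$
where $B$ is independent of $\cA$ and $\Theta_0$. Take $t_0=0$ and $p=q=\theta/2$ in section \ref{sect4}. By lemma \ref{lem:first}(ii) the location of the maximum (\ref{chidef}) is tight. Together with (\ref{Wlim}) this shows that $\chi^n_{p,q}\to\chi_\theta+\Theta_0$ in distribution along the subsequence. By lemma \ref{lem:first}(i) the variables $e^{\theta\chi^n_{p,q}}$ are uniformly integrable. So (\ref{rains}) gives
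\begin{equation}\label{final}
\EE\bigl[e^{\theta\chi_\theta}\bigr]\,\EE\bigl[e^{\theta\Theta_0}\bigr]=e^{\theta^3/12},\qquad\theta>0.
\end{equation}
The first factor does not depend on the weights, on $\xi_0$ or on the subsequence. We evaluate it in one special case.

Take $a=b$ and $c=\sqrt2\,a$, so that $\omega=\pi/2$ and $s=\pi/4$, and take $\xi_0=\pi/8$. Then $\varphi(\xi)=2/\sin2\xi$ and $F'(\xi)=-\tan\xi-\tan(s-\xi)$. From (\ref{Gprime}) we find
$$
\tau=\rho=\frac{2-\sqrt2}4,\qquad v=1,\qquad G'''(\xi_0)=8,\qquad\beta=2^{-5/6}.
$$
For these weights the model is the image of a uniform domino tiling of the Aztec diamond \cite{EKLP}, and its frozen corner is the corner growth model \cite{JPS}, \cite{JoSh}; see also \cite{CP2}. Precisely,
\begin{equation}\label{aztec}
\PP[X_1(N)>N]=\PP[\mathcal{T}_N+2N\le n],
\end{equation}
where $\mathcal{T}_N$ is the last-passage time from $(1,1)$ to $(N,N)$ for independent weights that take the value $j\ge0$ with probability $2^{-j-1}$. By \cite{JoSh},
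$$
\lim_{N\to\infty}\PP\bigl[\mathcal{T}_N+2N\le N/\tau+\gamma_*N^{1/3}x\bigr]=F_{TW}(x),\qquad
\gamma_*=\frac{2^{-1/6}(1+2^{-1/2})^{1/3}}{1-2^{-1/2}}.
$$
Choose $N=\lfloor\tau n-\beta n^{1/3}x/2\rfloor$. Since $\gamma_*\tau^{1/3}=\beta/(2\tau)$, the probability (\ref{aztec}) tends to $F_{TW}(x)$. On the other hand, whenever $\tau=\rho$ and $v=1$, (\ref{Ldef}) shows that for this choice of $N$
\begin{equation}\label{diag}
\{X_1(N)>N\}=\{L^n_1(t_n)<x_n\},
\end{equation}
where $t_n\to0$ and $x_n\to x$ are deterministic. So in this special case $\cL_1(0)=\cA_1(0)+\Theta_0$ has the same law as $\cA_1(0)$. By independence the characteristic function of $\Theta_0$ equals $1$ near the origin, and thus $\Theta_0=0$. By (\ref{final}),
$$
\EE\bigl[e^{\theta\chi_\theta}\bigr]=e^{\theta^3/12}.
$$

Return to general weights and general $\xi_0$. Now (\ref{final}) says that $\EE[e^{\theta\Theta_0}]=1$ for all $\theta>0$. Taking $\theta=1$ and $\theta=2$, we see that $e^{\Theta_0}$ has mean $1$ and variance $0$. Hence $\Theta_0=0$. Every subsequential limit of the tight sequence $L^n$ is therefore $(\cA_m(t)-t^2)_{m,t}$, which proves the theorem.
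\end{proof}

\begin{proof} (Corollary \ref{cor:asm}).
For $a=b=c$ we have $\omega=2\pi/3$, $s=\pi/3$ and $u(\xi)=\tan(3\xi/2)$. Since $\sin3\xi=4\sin\xi\,\sin(\pi/3-\xi)\sin(\pi/3+\xi)$, the equation $G'(\xi)=0$ becomes
$$
(1-\tau)\sin(\pi/3-\xi)+(1-\rho)\sin\xi=\sqrt3/2.
$$
The envelope of these lines is the arc of the ellipse
$$
(1-\tau)^2-(1-\tau)(1-\rho)+(1-\rho)^2=3/4
$$
from $(0,1/2)$ to $(1/2,0)$. This gives the formula for $\rho$. The law $\nu_{\xi_0}$ is geometric, so $\sigma^2=v(1+v)$, and the formulas for $v$ and $\beta$ come from proposition \ref{prop:curve}. On the diagonal $\tau=\rho=1-\sqrt3/2$, $v=1$ and $\rho''=4\sqrt3$, so $\beta/2=2^{-4/3}3^{-1/6}$. Since $\mathcal{N}_n\ge N$ if and only if $X_1(N)>N$, the last statement follows from (\ref{diag}) and theorem \ref{thm:main}.
\end{proof}

\begin{proof} (Corollary \ref{cor:goe}).
The random variable in the statement is $2^{2/3}\max_tL^n_1(t)+o(1)$. Let $t^*$ be the first time at which this maximum is attained. Take $t_0=0$. The walk $W^n_{-1,-1}$ is independent of the paths, and its mean and variance at time $t$ are both $(2+o(1))|t|$, uniformly in $t$. Let $R$ and $n$ be large. By Chebyshev's inequality, given any configuration with $|t^*|\ge R$, we have $W^n_{-1,-1}(t^*)\ge R$ with probability at least $1/2$. Hence
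$$
\PP[|t^*|\ge R]\le2\,\PP\bigl[\chi^n_{-1,-1}\ge L^n_1(0)+R\bigr],
$$
and $t^*$ is tight. By theorem \ref{thm:main}, $\max_tL^n_1(t)$ converges in distribution to $\max_t(\cA_1(t)-t^2)$. By \cite{JoPNG}, $2^{2/3}$ times this maximum has distribution $F_{GOE}$.
\end{proof}

\end{document}
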